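\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Classification of Blow-Up for the Non-linear Fokker--Planck Equation for Bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite-time blow-up of non-negative solutions of the Kaniadakis--Quarati equation
\[
\partial_tf=\Delta f+\dive\bigl(x\,f(1+f)\bigr),\qquad x\in\R^3,
\]
with no assumption of symmetry or size. Every singularity is one explicit bubble at the origin, and
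\[
\norm{f(t)}_\infty\sim C\,(T-t)^{-2n}\qquad\text{for an integer }n\ge1 .
\]
Every $n$ occurs, and $n=1$ is stable and generic. The proof uses the conservation of mass to read the width of the bubble from an outer problem which is analytic in time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the Cauchy problem
\begin{equation}\label{eq:KQ}
\begin{cases}
\partial_tf=\Delta f+\dive\bigl(x(\nu f+f^2)\bigr),&(t,x)\in(0,T)\times\R^3,\\
f(0,x)=f_0(x),&x\in\R^3.
\end{cases}
\end{equation}
Here $0\le\nu\le1$, $T=T(f_0)$ is the maximal time of existence, and $f_0$ is an arbitrary element of the non-negative cone $Y_+$ of the space $Y$ with norm
\[
\norm f_Y=\norm f_1+\norm{(1+|x|^2)f}_\infty .
\]
For $\nu=1$ this is the model of Kaniadakis and Quarati \cite{KQ} for a Bose gas, in which blow-up is associated with the onset of condensation. For $\nu=0$ it is the case $d=3$, $k=1$, $b=-x$ of
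\begin{equation}\label{eq:general}
\partial_tu+\dive(b\,u^{1+k})=\Delta u,\qquad x\in\R^d .
\end{equation}

Near a singularity the linear drift is negligible, and the remaining terms are invariant under $f\mapsto\lambda^{-2}f(t/\lambda^2,x/\lambda)$. This map multiplies the mass by $\lambda$, so the conservation of mass does not control small scales. The scaling suggests the rate $\norm{f(t)}_\infty\simeq(T-t)^{-1}$, which turns out never to occur. What does occur is a slow concentration along the family
\begin{equation}\label{eq:Q}
Q_\lambda(x)=\frac2{\lambda^2+|x|^2},\qquad \nabla Q_\lambda+xQ_\lambda^2=0,
\end{equation}
on which diffusion and quadratic drift cancel.

The range in which \eqref{eq:general} can blow up was determined by Bianchini and Leccese \cite{BL} for $d=1$ and by Leccese \cite{L} for $d\ge2$. For fields bounded in $L^{p,\infty}$, $p>d$, all solutions are global if $k\le k_c:=\frac1d-\frac1p$, and blow-up is possible if $k>k_c$. These proofs of blow-up, like that of Toscani \cite{To} for \eqref{eq:KQ}, argue by contradiction and do not describe the singularity. Its nature and profile are listed as an open question in \cite{CCLR}. Using formal asymptotics for radial solutions, Sopik, Sire and Chavanis \cite{SSC} predicted that $f\approx Q_{\lambda(t)}$ with $\lambda$ vanishing linearly; see \cite{CHW} for numerics. The closest rigorous work is that of Hopf \cite{H}, which follows the one-dimensional study \cite{CHR}. She continues radial solutions beyond blow-up and shows that $f=2|x|^{-2}+O(|x|^{-1})$ at singular times. For non-radial data she obtains the upper bound only. To our knowledge, the exact rate has not been established for any solution of \eqref{eq:KQ}, even a radial one.

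A classification of rates by an integer is known for gradient blow-up in the one-dimensional viscous Hamilton--Jacobi equation. It is due to Mizoguchi and Souplet \cite{MS}, after Porretta and Souplet \cite{PS}. That theory counts intersections of solutions, a tool which is not available here.

Our starting point is the idea of \cite{L} that the difference of two solutions is controlled by its mass. We apply it to two time translates of one solution. This bounds $\norm{\partial_tf}_1$, which is a \emph{subcritical} quantity; related bounds on time derivatives appear in \cite{CHR,H,PS}. Each time slice then solves an elliptic equation with a small source, and Onofri's inequality yields a monotonicity formula which forces it to be close to some $Q_\lambda$. Next we replace $Q_\lambda$ by $Q_0$ at a time $s$, and let the resulting singular function evolve, in complex time, with mass free to cross the origin. Its excess of mass gives a holomorphic function which approximates $\lambda$ with an error of order $\lambda^{3/2}$. Since $\frac32>1$, a quasi-analyticity argument shows that $\lambda$ vanishes to a finite integer order.

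\begin{theorem}[Classification]\label{thm:main}
Let $f_0\in Y_+$ with $T<\infty$, and define $\lambda(t)>0$ by $\norm{f(t)}_\infty=2\lambda(t)^{-2}$.
\begin{enumerate}
\item There is a constant $C$ such that, for $T/2\le t<T$ and $x\in\R^3$,
\[
\Bigl|f(t,x)-\frac2{\lambda(t)^2+|x|^2}\Bigr|\le\frac C{(\lambda(t)^2+|x|^2)^{3/4}} .
\]
\item There are an integer $n\ge1$ and a number $\kappa>0$ such that
\[
\lim_{t\uparrow T}\frac{\lambda(t)}{(T-t)^n}=\kappa,\qquad\text{that is,}\qquad\norm{f(t)}_\infty\sim2\kappa^{-2}(T-t)^{-2n}.
\]
\end{enumerate}
\end{theorem}

We call $n$ the \emph{order} of the blow-up. Let $\mathcal B\subset Y_+$ be the set of data with $T<\infty$, and $\mathcal B_n$ the set of those of order $n$. The prediction of \cite{SSC} is the generic case.

\begin{theorem}[Stability and genericity]\label{thm:generic}
\leavevmode
\begin{enumerate}
\item The set $\mathcal B_1$ is open in $Y_+$, and $T$ and $\kappa$ are continuous on it.
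\item Let $f_0,\varphi\in Y_+$, $\varphi\ne0$. For almost every $\theta>0$, the solution with datum $f_0+\theta\varphi$ is global or blows up with order one. In particular $\mathcal B_1$ is dense in $\mathcal B$.
\end{enumerate}
\end{theorem}

The list of rates cannot be shortened.

\begin{theorem}\label{thm:all}
For every $n\ge1$, the set $\mathcal B_n$ contains a radial function in $C_c^\infty(\R^3)$.
\end{theorem}

The first step of the method needs no structure on the field. It gives a lower bound in the supercritical range of \cite{L}.

\begin{theorem}\label{thm:rough}
Let $2\le d<p\le\infty$ and $k>k_c$, and let $b\in L^{p,\infty}(\R^d)$ be independent of time. If a solution of \eqref{eq:general} with datum $0\le u_0\in L^1\cap L^\infty$ blows up at time $T$, then there is $c>0$ such that, for $t$ close to $T$,
\[
\sup_{s\le t}\norm{u(s)}_\infty\ge c\,(T-t)^{-\frac{k_c}{k-k_c}} .
\]
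In particular the self-similar rate $(T-t)^{-dk_c/(2k)}$ is impossible when $(d-2)k<dk_c$.
\end{theorem}

Section \ref{sec:prelim} collects the linear tools and a lemma on holomorphic functions. Section \ref{sec:local} contains the local theory and the bound on the time derivative. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:profile} and \ref{sec:rate}, and the other three theorems in Sections \ref{sec:generic}, \ref{sec:all} and \ref{sec:rough}.

\section{Notation and Preliminaries}\label{sec:prelim}

These conventions hold throughout.
\begin{itemize}
\item $C$ and $c$ are positive constants whose values may vary. $B_r$ is the ball of radius $r$ centred at the origin, and $G_t$ is the heat kernel.
\item $[w]_\alpha=\norm{|x|^\alpha w}_\infty$, and $Z$ is the complex Banach space with norm $\norm w_Z=\norm w_1+[w]_{3/2}$.
\item $\Sigma=\{z\in\mathbb C:|\im z|<20\re z\}$ and $\Sigma_\delta=\Sigma\cap\{|z|<\delta\}$. The sector $\Sigma$ contains the disc $|z-1|\le\frac34$. For $z\in\Sigma$ we set $\vartheta_z(x)=\min\{1,|x|/|z|^{1/2}\}$.
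\item $D_\lambda=Q_0-Q_\lambda$. This function increases with $\lambda$, and
\begin{equation}\label{eq:D}
0\le D_\lambda\le2\lambda^2|x|^{-4},\qquad 0\le\partial_\lambda D_\lambda\le4\lambda|x|^{-4},\qquad\int D_\lambda\,dx=4\pi^2\lambda .
\end{equation}
\end{itemize}

\subsection{Classical estimates}

\begin{lemma}\label{lem:linear}
Let $\partial_tw=\Delta w+\dive(Vw)+a(t)w+g$ in $\R^3$, with $w$ and $V$ smooth for $t>0$ and $0\le a\le1$.
\begin{enumerate}
\item If $w_+\in C([0,t];L^1)$ and $V$ is bounded on $\{w>0\}$, then
\[
\norm{w_+(t)}_1\le e^t\Bigl(\norm{w_+(0)}_1+\int_0^t\norm{g_+(s)}_1\,ds\Bigr).
\]
Singularities at $x=0$ are allowed if $w<0$ near that point.
\item If $R\le1$ and $|V|\le C_0/R$ on $\mathcal C=[(t_0-R^2)_+,t_0]\times B_R(x_0)$, then
\[
|w(t_0,x_0)|\le C(C_0)\Bigl(R^{-3}\sup_{t\le t_0}\norm{w(t)}_1+R^2\sup_{\mathcal C}|g|+\mathbf 1_{t_0\le R^2}\sup_{B_R(x_0)}|w(0)|\Bigr).
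\]
\end{enumerate}
\end{lemma}

The first point is Kato's inequality integrated in space. The second is the local boundedness estimate of \cite[Chapter III, \S8]{LSU}, after scaling and the usual passage from $L^2$ to $L^1$.

We also use the elliptic estimates \cite[Theorems 8.17 and 8.18]{GT}. Let $\dive(\alpha\nabla w+Vw)=g$ in $B_{2R}(x_0)$, with $C_0^{-1}\le\alpha\le C_0$ and $|V|\le C_0/R$. Then
\begin{align}
\sup_{B_R(x_0)}|w|&\le C\bigl(R^{-3/2}\norm w_{L^2(B_{2R}(x_0))}+R^2\sup|g|\bigr),\label{eq:locbd}\\
\sup_{B_R(x_0)}w&\le C\bigl(\inf_{B_R(x_0)}w+R^2\sup|g|\bigr)\qquad\text{if }w\ge0.\label{eq:harnack}
\end{align}

\begin{theorem}[Onofri \cite{O}]\label{thm:onofri}
Let a bar denote the average over the unit sphere of $\R^3$. Every smooth function $w$ on the sphere satisfies $\log\overline{e^{2w}}\le2\overline w+\overline{|\nabla w|^2}$.
\end{theorem}

\subsection{The linearised kernel}

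The linearisation of $\Delta u+\dive(xu^2)$ at $Q_0$ is
\[
Lw=\Delta w+2\dive(xQ_0w)=-|x|^{-2}\mathcal H(|x|^2w),\qquad\mathcal H=-\Delta+2|x|^{-2}.
\]
Let $p_z(x,y)$ be the kernel of $e^{-z\mathcal H}$, where $\mathcal H$ is the Friedrichs extension. The semigroup of $L$ has kernel $K_z(x,y)=|x|^{-2}|y|^2p_z(x,y)$. We write
\[
K_zw=\int K_z(\cdot,y)w(y)\,dy,\qquad K_z\dive J=-\int\nabla_yK_z(\cdot,y)\cdot J(y)\,dy .
\]

\begin{lemma}\label{lem:kernel}
For $z\in\Sigma$ and $1\le\alpha\le\beta\le2$,
\begin{gather}
\norm{K_zw}_1+|z|\norm{\partial_zK_zw}_1\le C\norm{\vartheta_z^3w}_1,\qquad\norm{K_z\dive J}_1\le C|z|^{-1/2}\norm{\vartheta_z^2J}_1,\label{eq:K1}\\
[K_zw]_\alpha\le C|z|^{\frac{\alpha-\beta}2}[w]_\beta,\qquad[K_z\dive J]_\alpha\le C|z|^{\frac{\alpha-\beta-1}2}[J]_\beta,\label{eq:K2}
\end{gather}
and these operators are holomorphic in $z$. Moreover
\begin{equation}\label{eq:S}
S_z(y):=\int K_z(x,y)\,dx=\frac2{\sqrt\pi}\int_0^{|y|^2/(4z)}\xi^{1/2}e^{-\xi}\,d\xi .
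\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma_z$ stand for $C|z|^{-3/2}e^{-c|x-y|^2/|z|}$, with varying constants. We claim that
\begin{equation}\label{eq:p}
|p_z(x,y)|\le\vartheta_z(x)\vartheta_z(y)\Gamma_z,\qquad|\nabla_yp_z(x,y)|\le|z|^{-1/2}\vartheta_z(x)\Gamma_z .
\end{equation}
For $z=t>0$ the first bound is a theorem of Liskevich--Sobol and Milman--Semenov; see \cite[Theorem 2.1]{KMVZZ}, with $d=3$, $a=2$, $\sigma=-1$. The second follows from interior estimates on cylinders of radius $\frac14\min\{|y|,\sqrt t\}$.

For $z=t+is$, the operator $e^{-is\mathcal H}$ is unitary. Hence $|p_z(x,y)|\le\norm{p_{t/2}(x,\cdot)}_2\norm{p_{t/2}(\cdot,y)}_2$, and similarly for $\nabla_yp_z$. This gives \eqref{eq:p} without the exponential factor on compact subsets of $\{\re z>0\}$. The two-constants theorem, applied with the real bounds on $[\frac12,2]$, restores that factor on $\overline\Sigma\cap\{|z|=1\}$ with a smaller $c$. Scaling gives \eqref{eq:p}. The argument also works in a slightly larger sector, so Cauchy's formula bounds the derivatives in $z$.

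Since $|y|/|x|\le(1+|x-y|/|z|^{1/2})\,\vartheta_z(y)/\vartheta_z(x)$, we obtain
\begin{equation}\label{eq:Kpoint}
|K_z|+|z||\partial_zK_z|\le\frac{\vartheta_z(y)^3}{\vartheta_z(x)}\Gamma_z,\qquad|\nabla_yK_z|\le|z|^{-1/2}\frac{\vartheta_z(y)^2}{\vartheta_z(x)}\Gamma_z .
\end{equation}
Now \eqref{eq:K1} follows from $\int\vartheta_z(x)^{-1}\Gamma_z\,dx\le C$. For \eqref{eq:K2} we scale to $|z|=1$ and use
\[
\vartheta_1(x)^{-1}\int\vartheta_1(y)^2|y|^{-\beta}\Gamma_1\,dy\le C\vartheta_1(x)^{-1}(1+|x|)^{-\beta}\le C|x|^{-\alpha}.
\]
Finally, scaling and rotation invariance give $S_t(y)=\mathcal S(|y|^2/4t)$, with $\mathcal S(0)=0$ and $\mathcal S(\infty)=1$. The adjoint equation $\partial_tS=\Delta S-4|y|^{-2}y\cdot\nabla S$ reads $\xi\mathcal S''=(\frac12-\xi)\mathcal S'$. This gives \eqref{eq:S} for real $z$, and hence on $\Sigma$.
\end{proof}

\subsection{Holomorphic approximation}

The next lemma is an iteration of Campanato type. Taylor polynomials are replaced by de la Vall\'ee Poussin means, so that the constant does not depend on $\mu$.

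\begin{lemma}\label{lem:approx}
Let $\mu,\eps>0$, $R_j=e^{-j/\mu}$ and $\mathbb D_j=\{|\zeta|<R_j\}$. For $j\ge0$ let $h_j$ be holomorphic on $\mathbb D_j$, set $h_{-1}=0$, and assume that $|h_j-h_{j-1}|\le\eps e^{-j}$ on $\mathbb D_j$. Then there is a polynomial $\Pi$ such that
\[
|\Pi|\le C\eps\ \text{ on }\mathbb D_0,\qquad|h_j-\Pi|\le C\eps e^{-11j/12}\ \text{ on }\mathbb D_j,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(-\frac{23}{24},\frac{23}{24})$ equal to $1$ on $[0,\frac{11}{12}]$, and write $\chi(s)=\int\hat\chi(\xi)e^{is\xi}d\xi$. The operator
\[
\mathcal Vh(\zeta)=\int\hat\chi(\xi)\,h(e^{i\xi/\mu}\zeta)\,d\xi
\]
multiplies the $l$-th Taylor coefficient by $\chi(l/\mu)$. Its norm on the bounded holomorphic functions on any $\mathbb D_j$ is at most $\norm{\hat\chi}_1$.

Put $d_i=h_i-h_{i-1}$. Then $\mathcal Vd_i$ is a polynomial of degree at most $\frac{23}{24}\mu$, while $d_i-\mathcal Vd_i$ vanishes at $0$ to order at least $\frac{11}{12}\mu$. The maximum principle, outside and inside $\mathbb D_i$ respectively, gives on $\mathbb D_j$
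\[
|\mathcal Vd_i|\le C\eps e^{-i}e^{\frac{23}{24}(i-j)}\quad(i\ge j),\qquad|d_i-\mathcal Vd_i|\le C\eps e^{-i}e^{-\frac{11}{12}(j-i)}\quad(i\le j).
\]
Take $\Pi=\sum_{i\ge0}\mathcal Vd_i$. Then $h_j-\Pi=\sum_{i\le j}(d_i-\mathcal Vd_i)-\sum_{i>j}\mathcal Vd_i$, and summing the geometric series gives both bounds.
\end{proof}

\section{Local existence and a priori estimates}\label{sec:local}

\subsection{Local well-posedness}

The substitution
\[
f(\tau,x)=e^{2\nu\tau}u\Bigl(\frac{e^{2\nu\tau}-1}{2\nu},e^{\nu\tau}x\Bigr),
\]
which is the identity for $\nu=0$, turns \eqref{eq:KQ} into
\begin{equation}\label{eq:u}
\partial_tu=\Delta u+\dive(xu^2)+a(t)u,\qquad a(t)=\frac\nu{1+2\nu t},\qquad u_0=f_0 .
\end{equation}
It maps $Q_\lambda$ to $Q_{e^{-\nu\tau}\lambda}$ and changes time by a diffeomorphism. It is therefore enough to prove Theorems \ref{thm:main}--\ref{thm:all} for \eqref{eq:u}. On $\{\re z\ge0\}$ the coefficient $a$ is holomorphic, with $|a|\le1$ and $|a'|\le2$. From now on $T$ refers to $u$, and for $u\not\equiv0$ we set
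\[
\norm{u(t)}_\infty=2\lambda(t)^{-2},\qquad\rho(t,x)=(\lambda(t)^2+|x|^2)^{1/2},\qquad M(z)=\norm{u_0}_1\sqrt{1+2\nu z}.
\]

\begin{proposition}\label{prop:local}
Each $u_0\in Y_+$ generates a unique maximal solution $u\in C([0,T);L^1)\cap L^\infty_{\rm loc}([0,T);Y)$ of \eqref{eq:u}. It is non-negative, smooth for $t>0$, and belongs to $C^1((0,T);Y)$. Moreover:
\begin{enumerate}
\item $T$ is lower semicontinuous on $Y_+$. For $0<t<T$, both $u\in L^\infty([0,t];Y)$ and $\partial_tu(t)\in Y$ depend continuously on $u_0$.
\item $\norm{u(t)}_1=M(t)$, and ordered data give ordered solutions.
\item If $A\ge2$ and $u_0\le\min\{A|x|^{-2},\,Q_0+A|x|^{-3/2}\}$, then
\begin{equation}\label{eq:barrier}
u(t,x)\le\min\bigl\{Ae^t|x|^{-2},\ Q_0+Ae^{2t}|x|^{-3/2}\bigr\}.
\end{equation}
\item If $T<\infty$, then $\lambda(t)\to0$ as $t\uparrow T$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $z\in\Sigma_1$ we have $\norm{G_z*w}_Y+|z|^{1/2}\norm{\nabla G_z*w}_Y\le C\norm w_Y$. Also $\norm{xw_1w_2}_Y\le\norm{w_1}_Y\norm{w_2}_Y$. Duhamel's formula is thus a contraction on a ball of bounded holomorphic maps $\Sigma_\delta\to Y$, with $\delta$ depending only on $\norm{u_0}_Y$, and likewise for real times. This gives existence, uniqueness and, with Cauchy's formula, point (1). It also shows that $\norm{u(t)}_Y\to\infty$ if $T<\infty$. Smoothness is interior regularity, and the mass identity follows by integration. Non-negativity and comparison follow from Lemma \ref{lem:linear}(1), since $xu$ is bounded on compact time intervals.

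For (3), let $r=|x|>0$ and $\mathcal AW=\Delta W+\dive(xW^2)$. A direct computation gives
\[
\mathcal A(\alpha r^{-2})=\alpha(2-\alpha)r^{-4},\qquad\mathcal A(Q_0+\alpha r^{-3/2})=-\tfrac54\alpha r^{-7/2}.
\]
As $r^{-2}\le r^{-3/2}+r^{-7/2}$, both functions $W$ in \eqref{eq:barrier} are supersolutions away from the origin. Lemma \ref{lem:linear}(1) applies to $w=u-W$, because $w<0$ near the origin and $|x|(u+W)\le2|x|u$ on $\{w>0\}$. Every datum satisfies the hypothesis of (3) for some $A$, so only the norm $\norm{u(t)}_\infty$ can blow up. This proves (4).
\end{proof}

\subsection{The mass of the time derivative}

We shall need constants which are uniform over families of solutions.

\begin{definition}
Let $A\ge2$. A solution $u\not\equiv0$ is \emph{$A$-admissible} if $\partial_tu\in C([0,T);L^1\cap L^\infty)$, the hypothesis of Proposition \ref{prop:local}(3) holds, and
\[
\norm{u_0}_1+\norm{\partial_tu(0)}_1\le A,\qquad|\partial_tu(0,x)|\le A\bigl(1+\rho(0,x)^{-3}\bigr).
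\]
We then consider only times $t<T_A:=\min\{T,A\}$, and constants depend only on $A$.
\end{definition}

Moving the origin of time to $t_0$ merely replaces $\nu$ by $a(t_0)\in[0,1]$. By Proposition \ref{prop:local}, any solution with $T<\infty$ becomes $A$-admissible, for some $A\ge T+1$, when restarted at a time $t_0\in(0,T)$. The same $A$ serves for all nearby data. An admissible solution satisfies
\begin{equation}\label{eq:upper}
u\le C\rho^{-2},\qquad|x|u\le C\rho^{-1}.
\end{equation}

\begin{lemma}\label{lem:dt}
If $u$ is $A$-admissible, then
\[
\norm{\partial_tu(t)}_1\le C,\qquad|\partial_tu|\le C(1+\rho^{-3}),
\]
and $\min\{\lambda,1\}$ is Lipschitz on $[0,T_A)$ with a constant $C_L=C_L(A)$.
\end{lemma}

\begin{proof}
The function $w=\partial_tu$ solves $\partial_tw=\Delta w+\dive(2xu\,w)+aw+a'u$. Lemma \ref{lem:linear}(1), applied to $\pm w$, gives the first bound. By Lemma \ref{lem:linear}(2) and \eqref{eq:upper},
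\begin{equation}\label{eq:cyl}
|w(t_0,x_0)|\le CR^{-3}\qquad\text{if }R\le1\text{ and }\rho\ge R/2\text{ on }\mathcal C .
\end{equation}
The choice $R=\min\{1,|x_0|/2\}$ gives $|w|\le C(1+|x|^{-3})$.

Let $\ell=\min\{\lambda,\lambda_0\}$, with $\lambda_0\le1$ to be fixed. The function $\lambda$ is locally Lipschitz, with $|\lambda'|\le\frac14\lambda^3\norm w_\infty$. The function
\[
q(t)=\min\bigl\{\ell(s)/\ell(t):(t-\ell(t)^2)_+\le s\le t\bigr\}
\]
is continuous, and $q(0)=1$. As long as $q\ge\frac12$, the bound \eqref{eq:cyl} with $R=\ell(t)$ gives $\norm{w(t)}_\infty\le C\ell(t)^{-3}$. Hence $|\ell'|\le C_1$, with $C_1$ independent of $\lambda_0$, and so $q\ge1-C_1\lambda_0$. We fix $\lambda_0\le1/(4C_1)$. By continuity $q\ge\frac34$ on all of $[0,T_A)$. Thus $\norm w_\infty\le C(1+\lambda^{-3})$, and the remaining claims follow.
\end{proof}

In particular, if $T<A$, then
\begin{equation}\label{eq:linear}
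\lambda(t)\le C_L(T-t)\qquad\text{for }T-t<1/C_L .
\end{equation}

\section{Blow-up profile}\label{sec:profile}

The following proposition contains Theorem \ref{thm:main}(1).

\begin{proposition}\label{prop:profile}
If $u$ is $A$-admissible, then $|u-Q_{\lambda(t)}|\le C\rho^{-3/2}$ on $[0,T_A)\times\R^3$.
\end{proposition}

\begin{proof}
Fix $t$. By \eqref{eq:upper}, the maximum of $u$ is attained in $B_{C_0\lambda}$ for some constant $C_0\ge2$. Let $r_0=r_0(A)$ be small. Where $\rho\ge r_0/C_0$ the claim follows from \eqref{eq:upper}. We may therefore assume $C_0\lambda\le r_0$ and prove the claim on $B_{r_0}$. By Lemma \ref{lem:dt},
\begin{equation}\label{eq:elliptic}
\dive(\nabla u+xu^2)=g:=\partial_tu-au,\qquad\norm g_1\le C,\qquad|g|\le C\rho^{-3}\ \text{ on }B_1 .
\end{equation}
A bar denotes the average over $\partial B_r$.

\emph{Step 1: a lower bound.} Apply \eqref{eq:harnack}, with $V=xu$, on $B_{C_0\lambda}$ and along chains of balls covering a sphere. This gives
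\begin{equation}\label{eq:harn2}
2\lambda^{-2}\le C\Bigl(\inf_{B_{C_0\lambda}}u+\lambda^{-1}\Bigr),\qquad\overline u\le C\Bigl(\inf_{\partial B_r}u+r^{-1}\Bigr)\quad(\lambda\le r\le3r_0).
\end{equation}
For small $r_0$, the first inequality gives $u\ge c\lambda^{-2}$ on $B_{C_0\lambda}$. Integrating \eqref{eq:elliptic} over $B_r$, we find $r^2(\overline u{}'+r\overline{u^2})\ge-C$. With the second bound in \eqref{eq:barrier}, this yields
\[
(r^2\overline u)'\ge r\,\overline{u(2-r^2u)}-C\ge-Cr^{-1/2}.
\]
Hence $r^2\overline u\ge c-Cr_0^{1/2}\ge c/2$ for $\lambda\le r\le3r_0$. The second inequality in \eqref{eq:harn2} now gives
\begin{equation}\label{eq:twosided}
c\rho^{-2}\le u\le C\rho^{-2}\qquad\text{on }B_{3r_0}.
\end{equation}
From here on $r_0$ is fixed.

\emph{Step 2: a monotonicity formula.} Define
\[
\phi=\frac1u-\frac{|x|^2}2,\qquad E(r)=\int_{B_r}u^2|\nabla\phi|^2\,dx,\qquad\omega(r)=\osc_{B_r}\phi .
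\]
The function $\phi$ would be constant if $u$ were one of the profiles \eqref{eq:Q}. Here $-\dive(u^2\nabla\phi)=g$ and $|\phi|\le C\rho^2$ on $B_{3r_0}$. Testing with $\chi^2\phi$, where $\chi$ is a cut-off between $B_{2r_0}$ and $B_{3r_0}$, we get $E(2r_0)\le C$.

Let $\phi_r=\overline{u^2\phi}/\overline{u^2}$, and let $\nabla_T$ be the tangential gradient. Jensen's inequality and Theorem \ref{thm:onofri}, applied to $\log u$, give
\[
\overline{u^2(\phi-\phi_r)^2}=1-\frac{\overline u^2}{\overline{u^2}}\le\log\frac{\overline{u^2}}{\overline u^2}\le r^2\,\overline{|\nabla_T\log u|^2}=r^2\,\overline{u^2|\nabla_T\phi|^2}.
\]
Therefore
\begin{align*}
E(r)&=\int_{\partial B_r}(\phi-\phi_r)u^2\partial_r\phi+\int_{B_r}g\,(\phi-\phi_r)\\
&\le r\Bigl(\int_{\partial B_r}u^2|\nabla_T\phi|^2\Bigr)^{1/2}\Bigl(\int_{\partial B_r}u^2|\partial_r\phi|^2\Bigr)^{1/2}+C\omega(r)\le\frac r2E'(r)+C\omega(r).
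\end{align*}
This says that $(r^{-2}E)'\ge-Cr^{-3}\omega$, so
\begin{equation}\label{eq:mono}
E(r)\le Cr^2\Bigl(1+\int_r^{2r_0}s^{-3}\omega(s)\,ds\Bigr).
\end{equation}

\emph{Step 3: decay of the oscillation.} Let $\lambda\le r\le r_0$. On $\{r/4<|x|<2r\}$ the coefficient $r^4u^2$ is bounded above and below, and $r^4|g|\le Cr$. By \eqref{eq:locbd} and Poincar\'e's inequality,
\[
\osc_{\{r/2\le|x|\le r\}}\phi\le Cr^{3/2}E(2r)^{1/2}+Cr^3 .
\]
The same bound holds for $\osc_{B_\lambda}\phi$, with $r=\lambda$. Summing over dyadic annuli, we see that if $E(r)\le Cr^\alpha$ on $[\lambda,2r_0]$ with $0\le\alpha\le2$, then $\omega(r)\le Cr^{(3+\alpha)/2}$ on that interval.

We start from $\omega(r)\le Cr^2$. Then \eqref{eq:mono} gives $E(r)\le Cr^2|\log r|\le Cr^{3/2}$, so $\omega(r)\le Cr^{9/4}$. A second use of \eqref{eq:mono} gives $E(r)\le Cr^2$, so $\omega(r)\le Cr^{5/2}$. Thus $|\phi-\phi(0)|\le C\rho^{5/2}$ on $B_{r_0}$.

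Now $\phi(0)\ge\lambda^2/2$, while $\phi\le\lambda^2/2$ at a maximum point of $u$, which lies in $B_{C_0\lambda}$. Hence $|\phi(0)-\lambda^2/2|\le C\lambda^{5/2}$, and $|1/u-1/Q_\lambda|\le C\rho^{5/2}$. Multiplying by $uQ_\lambda\le C\rho^{-4}$ ends the proof.
\end{proof}

\section{Quantisation of the rate}\label{sec:rate}

\subsection{The outer problem}

Let $u$ be $A$-admissible. We remove the bubble and add the fixed function $Q_1$, which restores integrability:
\[
U(t)=u(t)-Q_{\lambda(t)}+Q_1 .
\]
Whenever $\lambda(t)\le1$, Proposition \ref{prop:profile} and \eqref{eq:D} give
\begin{equation}\label{eq:massU}
\norm{U(t)}_Z\le C,\qquad\lambda(t)=1+\frac1{4\pi^2}\Bigl(\int U(t)\,dx-M(t)\Bigr).
\end{equation}
By \eqref{eq:Q} and \eqref{eq:u}, the function $w=u-Q_\lambda$ satisfies, for $x\ne0$,
\begin{gather*}
\partial_tw=Lw+\dive(xw^2)+a(w+Q_0)+\mathcal R,\\
\mathcal R=-2\dive(xD_\lambda w)-aD_\lambda+\partial_tD_{\lambda(t)} .
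\end{gather*}
Equivalently, $\partial_tU=LU+\mathcal N(t,U)+\mathcal R$, where
\[
\mathcal N(z,v)=\dive\bigl(xv(v-2Q_1)\bigr)+a(z)v+F(z),\qquad F(z)=a(z)D_1-2\dive(xQ_1D_1).
\]
The function $F$ satisfies $\norm F_1+[F]_2\le C$ and $\int F\,dx=4\pi^2a$. The outer problem is obtained by dropping $\mathcal R$:
\begin{equation}\label{eq:outer}
v(z)=K_{z-s}v_0+\int_s^zK_{z-\zeta}\,\mathcal N(\zeta,v(\zeta))\,d\zeta ,
\end{equation}
where the integral is taken along the segment.

\begin{lemma}\label{lem:outer}
For each $R>0$ there are $\delta\in(0,1)$ and $C$ with the following property. If $s\ge0$ and $\norm{v_0}_Z\le R$, then \eqref{eq:outer} has a holomorphic solution $v(\cdot;s,v_0):s+\Sigma_\delta\to Z$, with
\begin{equation}\label{eq:short}
\norm{v(z)-K_{z-s}v_0}_Z\le C|z-s|^{1/4}\le1 .
\end{equation}
For real times it is the only solution bounded in $Z$. For two such data,
\begin{equation}\label{eq:lip}
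\norm{v(z;s,v_0)-v(z;s,\tilde v_0)}_1\le C\norm{v_0-\tilde v_0}_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Sigma_1$. Lemma \ref{lem:kernel} gives $\norm{K_zv}_Z\le C\norm v_Z$ and $\norm{K_zF}_Z\le C|z|^{-1/4}$. Since $\vartheta_z(y)^2|y|^{-1/2}\le|z|^{-1/4}$, it also gives
\begin{equation}\label{eq:bilinear}
\begin{aligned}
\norm{K_z\dive(xv_1v_2)}_1&\le C|z|^{-3/4}[v_1]_{3/2}\norm{v_2}_1,\\
[K_z\dive(xv_1v_2)]_{3/2}&\le C|z|^{-3/4}[v_1]_{3/2}[v_2]_{3/2}.
\end{aligned}
\end{equation}
For small $\delta$, the right-hand side of \eqref{eq:outer} is therefore a contraction on the holomorphic maps at distance at most $1$ from $K_{z-s}v_0$, and \eqref{eq:short} holds. Uniqueness and \eqref{eq:lip} follow from the first line of \eqref{eq:bilinear} and the singular Gronwall inequality along rays.
\end{proof}

\subsection{Holomorphic approximation of the width}

By \eqref{eq:massU} and \eqref{eq:short}, we can fix $R=R(A)$ which bounds in $Z$ both $U(s)$ and the solution $v^s:=v(\cdot;s,U(s))$, whenever $\lambda(s)\le1$. This fixes $\delta=\delta(A)$. In analogy with \eqref{eq:massU}, define
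\[
P_s(z)=1+\frac1{4\pi^2}\Bigl(\int v^s(z)\,dx-M(z)\Bigr),\qquad z\in s+\Sigma_\delta .
\]
This function is holomorphic, bounded by $C$, and real on the real axis. By \eqref{eq:lip}, among $A$-admissible solutions it depends continuously on $u(s)\in L^1\cap L^\infty$, uniformly in $z$. Its domain reaches beyond the blow-up time when $s$ is close to $T$.

\begin{proposition}\label{prop:P}
Let $0\le s<t<\min\{T_A,s+\delta\}$, and assume that $\Lambda:=\max_{[s,t]}\lambda\le1$. Then
\begin{align}
|P_s(t)-\lambda(t)|&\le C\Lambda^{3/2},\label{eq:P1}\\
|P_s(z)-P_t(z)|&\le C\Lambda^{3/2}\qquad\text{for }z\in t+\Sigma,\ |z-s|<\delta.\label{eq:P2}
\end{align}
\end{proposition}

\begin{proof}
We test the equation for $U$ with $K_{t-\tau}(x,\cdot)$. By \eqref{eq:Kpoint}, this function is $O(|y|^3)$ near the origin and its gradient is $O(|y|^2)$. Since $U$ is smooth in space, no boundary term appears there. So $U$ satisfies \eqref{eq:outer} at $z=t$, with the additional term $\int_s^tK_{t-\tau}\mathcal R(\tau)\,d\tau$. We claim that
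\begin{equation}\label{eq:error}
\Bigl\lVert\int_s^tK_{t-\tau}\mathcal R(\tau)\,d\tau\Bigr\rVert_1\le C\Lambda^{3/2}.
\end{equation}

For the first term of $\mathcal R$, Proposition \ref{prop:profile} gives $|yD_\lambda w|\le C|y|^{-1/2}D_\Lambda$. Also $\int_0^\infty\sigma^{-1/2}\vartheta_\sigma(y)^2d\sigma=4|y|$. By \eqref{eq:K1}, this term contributes at most
\[
C\int|y|^{1/2}D_\Lambda\,dy=C\Lambda^{3/2}.
\]
For the other two terms we use $\norm{\vartheta_\sigma^3|y|^{-4}}_1=6\pi\sigma^{-1/2}$. Together with \eqref{eq:D}, \eqref{eq:K1} and $|\lambda'|\le C_L$, this gives
\[
\norm{K_\sigma D_\lambda}_1+\sigma\norm{(\partial_\sigma K_\sigma)D_\lambda}_1\le C\Lambda^2\sigma^{-1/2},\qquad\norm{K_\sigma\partial_\tau D_{\lambda(\tau)}}_1\le C\Lambda\sigma^{-1/2}.
\]
So $aD_\lambda$ contributes at most $C\Lambda^2$. We split the integral of the last term at $t'=\max\{s,t-\Lambda\}$. The part over $[t',t]$ is at most $C\Lambda\int_0^\Lambda\sigma^{-1/2}d\sigma\le C\Lambda^{3/2}$. If $t'>s$, an integration by parts in $\tau$ bounds the part over $[s,t']$ by
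\[
C\Lambda^2\Bigl(\Lambda^{-1/2}+\int_\Lambda^\infty\sigma^{-3/2}d\sigma\Bigr)\le C\Lambda^{3/2}.
\]
This proves \eqref{eq:error}, with $t$ replaced by any time in $(s,t]$ as well.

Both $U$ and $v^s$ are bounded in $Z$. Hence \eqref{eq:bilinear} and the singular Gronwall inequality give
\[
\norm{U(t)-v^s(t)}_1\le C\Lambda^{3/2}.
\]
With \eqref{eq:massU}, this is \eqref{eq:P1}. By uniqueness, $v^s(z)=v(z;t,v^s(t))$ for real $z\in(t,s+\delta)$. By analytic continuation the identity holds on the convex set in \eqref{eq:P2}. Now \eqref{eq:lip} gives \eqref{eq:P2}.
\end{proof}

\subsection{The order is a finite integer}

To exclude vanishing of infinite order, we iterate Lemma \ref{lem:approx} on one fixed time interval. This requires a coordinate in which the domains of the functions $P_s$ contain large enough discs. On the unit disc let $\Phi(\zeta)=1-\sqrt{1-\zeta}$. It increases from $0$ to $1$ on $[0,1]$, with $\Phi(\sigma)\le\sigma$ and $\Phi'(0)=\frac12$.

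\begin{lemma}\label{lem:geom}
If $0<\sigma\le1$ and $|\zeta|<\sigma^{5/4}$, then $\Phi(\sigma)-\Phi(\zeta)\in\Sigma$.
\end{lemma}

\begin{proof}
Write $\sqrt{1-\zeta}=\xi+i\xi'$, $p=\sqrt{1-\sigma}$ and $q=\sqrt{1-\sigma^{5/4}}$. Then $\xi>0$ and $\xi^2>q^2+\xi'^2$. We must show that $|\xi'|<20(\xi-p)$.

If $\sigma\ge\frac12$, the convexity of $\sigma^{5/4}$ gives $q^2\ge2(1-2^{-5/4})p^2\ge\frac{10}9p^2$. By the Cauchy--Schwarz inequality, $\xi>(3q+|\xi'|)/\sqrt{10}\ge p+|\xi'|/4$.

If $\sigma\le\frac12$, then $\xi-p>q-p\ge(\sigma-\sigma^{5/4})/2\ge\sigma/13$, while $|\xi'|=|\im\zeta|/(2\xi)\le\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a restart, $u$ is $A$-admissible with $A>T$. Point (1) is Proposition \ref{prop:profile}. For point (2), let $\eta=\eta(A)>0$ be a small number, fixed below. For $r>0$ and $N\ge1$, consider the statement
\begin{equation}\tag{$H_N$}
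\lambda\bigl(T-r\Phi(\sigma)\bigr)\le\eta\,\sigma^N\qquad\text{for all }0<\sigma\le1 .
\end{equation}

\emph{Choice of $r$.} Put $h_0(\zeta)=P_{T-r}(T-r\Phi(\zeta))$ for $|\zeta|<1$. Fix $s<T$ close to $T$. By \eqref{eq:linear} and \eqref{eq:P1}, $|P_s(T)|\le C(T-s)^{3/2}$. By \eqref{eq:P2} and the continuity of $P_s$ at $T$,
\[
\limsup_{r\to0}\ \sup_{|\zeta|<1}|h_0(\zeta)|\le C(T-s)^{3/2}.
\]
As $s$ is arbitrary, this limit is zero. We fix $r$ so small that $3r<\delta$, $|h_0|\le\eta^{3/2}$ and, by \eqref{eq:linear}, $(H_1)$ holds.

\emph{The iteration.} Assume $(H_N)$. Set
\[
\mu=\tfrac65N,\qquad N'=\tfrac{11}{12}\mu=\tfrac{11}{10}N,\qquad R_j=e^{-j/\mu},\qquad s_j=T-r\Phi(R_j^{4/5}).
\]
By Lemma \ref{lem:geom}, $T-r\Phi(\zeta)\in s_j+\Sigma_\delta$ for $\zeta\in\mathbb D_j$. So $h_j(\zeta)=P_{s_j}(T-r\Phi(\zeta))$ is holomorphic on $\mathbb D_j$; for $j=0$ it is the function above. By $(H_N)$,
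\[
\sup_{[s_j,T)}\lambda^{3/2}\le\eta^{3/2}R_j^{6N/5}=\eta^{3/2}e^{-j}.
\]
Proposition \ref{prop:P} then gives
\begin{align*}
|h_j-h_{j-1}|&\le C\eta^{3/2}e^{-j}\quad\text{on }\mathbb D_j,\\
\bigl|h_j(\sigma)-\lambda(T-r\Phi(\sigma))\bigr|&\le C\eta^{3/2}e^{-j}\quad\text{for }0<\sigma<R_j .
\end{align*}
We apply Lemma \ref{lem:approx}. For $R_{j+1}\le\sigma<R_j$ we have $e^{-11j/12}\le e\,\sigma^{N'}$. Hence there is a polynomial $\Pi$ with
\begin{equation}\label{eq:dichotomy}
\sup_{|\zeta|<1}|\Pi|\le C_*\eta^{3/2},\qquad\bigl|\lambda(T-r\Phi(\sigma))-\Pi(\sigma)\bigr|\le C_*\eta^{3/2}\sigma^{N'}\quad(0<\sigma\le1).
\end{equation}
The constant $C_*$ depends on $A$, but not on $N$, $r$ or $\eta$. At the outset we choose $\eta<1$ with $2C_*\eta^{1/2}\le1$.

Suppose that $\Pi$ has a non-zero coefficient of degree less than $N'$, and let $n$ be the least such degree. By \eqref{eq:dichotomy}, $\lambda(t)/(T-t)^n$ has a finite non-zero limit $\kappa$. Since $\lambda>0$ and $\lambda\to0$, we have $\kappa>0$ and $n\ge1$, which is the theorem.

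Otherwise Schwarz's lemma gives $|\Pi(\sigma)|\le C_*\eta^{3/2}\sigma^{N'}$. Then \eqref{eq:dichotomy} gives $(H_{N'})$, with the same $\eta$ and $r$. If this second case occurred at every step, $(H_N)$ would hold for arbitrarily large $N$. Then $\lambda$ would vanish on $(T-r,T)$, which is impossible because $u(t)$ is bounded for $t<T$.
\end{proof}

\section{Stability and genericity}\label{sec:generic}

For a solution that blows up, let $\kappa_1=\lim_{t\uparrow T}\lambda(t)/(T-t)$. The order is one exactly when $\kappa_1>0$.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
\emph{Point (1).} Let $u$ be $A$-admissible with $T<A$. Let $s=T-2r$, with $r$ small in terms of $A$, and set $R_j=e^{-2j/3}$ and $s_j=T-2rR_j$. By \eqref{eq:linear} and \eqref{eq:P2}, Lemma \ref{lem:approx} applies to $h_j(\zeta)=(P_{s_j}-P_s)(T-r\zeta)$, with $\mu=\frac32$ and $\eps=Cr^{3/2}$. The function $\Psi(z)=P_s(z)+\Pi((T-z)/r)$ thus satisfies
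\[
|P_{s_j}(z)-\Psi(z)|\le Cr^{3/2}R_j^{11/8}\qquad\text{for }|z-T|<rR_j .
\]
By \eqref{eq:P1}, $\lambda(t)=\Psi(t)+o(T-t)$. So $\Psi(T)=0$ and $\Psi'(T)=-\kappa_1$. Writing $\tau_j=rR_j/2$ and using $|\Pi'(0)|\le Cr^{3/2}$, we obtain
\begin{equation}\label{eq:slope}
|P_s'(T)+\kappa_1|\le C(T-s)^{1/2},\qquad P_{s_j}(T+\tau_j)=-\kappa_1\tau_j+o(\tau_j)\quad(j\to\infty).
\end{equation}

Now let $u_0\in\mathcal B_1$ and $u_0^m\to u_0$ in $Y_+$; a superscript $m$ marks the corresponding objects. After a common restart, $u$ and all $u^m$ with $m$ large are $A$-admissible with one $A\ge T+1$. We know that $\liminf T^m\ge T$, and that $P_s^m\to P_s$ uniformly for each fixed $s<T$ close to $T$.

Fix a large $j$, and suppose that $T^m>T+\tau_j$ along a subsequence. By Lemma \ref{lem:dt}, $\lambda^m\le C\tau_j$ on $[s_j,T+\tau_j]$ for large $m$. So \eqref{eq:P1} gives
\[
0<\lambda^m(T+\tau_j)\le P^m_{s_j}(T+\tau_j)+C\tau_j^{3/2}.
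\]
As $m\to\infty$, the right-hand side tends to $-\kappa_1\tau_j+o(\tau_j)<0$, a contradiction. Hence $T^m\to T$. The first bound in \eqref{eq:slope}, applied to $u$ and to $u^m$, now gives $\limsup_m|\kappa_1^m-\kappa_1|\le C(T-s)^{1/2}$ for every $s$ close to $T$. Therefore $\kappa_1^m\to\kappa_1>0$.

\emph{Point (2).} We use a monotonicity argument in the spirit of Struwe \cite{St}. By comparison, $\theta\mapsto T(u_0+\theta\varphi)$ is non-increasing. It is thus differentiable almost everywhere on the set where it is finite. Let $\theta$ be a point of differentiability, and let $u$ be the corresponding solution, with blow-up time $T$. We show that its order is one. The constants below may depend on $u$ and $\varphi$, but not on $h$.

For small $h>0$, let $\tilde u$ have datum $u_0+(\theta+h)\varphi$. There is $\Theta>0$ such that $\tilde u$ exists beyond $t_*=T-\Theta h$. Restarted at $T/2$, both solutions are $A$-admissible, with $A$ independent of $h$. The increment $w=\tilde u-u\ge0$ solves
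\[
\partial_tw=\Delta w+\dive\bigl(x(u+\tilde u)w\bigr)+aw,\qquad w(0)=h\varphi .
\]
We claim that a fixed fraction of its mass reaches a ball of radius $O(h)$. Fix $t_1<T$ close to $T$. For $t_1\le t\le t_*$ put
\[
R_*=24C_L\Theta h,\qquad R(t)^2=R_*^2+\tfrac12(t_*-t),\qquad\xi=\frac{|x|}{R(t)},\qquad\psi=(1-\xi^{5/2})_+ .
\]
The radius $R$ is small, so \eqref{eq:linear} gives
\begin{equation}\label{eq:lamR}
\lambda\le R_*/24+2C_LR^2\le R/12 .
\end{equation}
On $B_R$ we compute
\begin{align*}
I&:=\partial_t\psi+\Delta\psi-(u+\tilde u)\,x\cdot\nabla\psi\\
&=\frac{5\xi^{1/2}}{2R^2}\Bigl(|x|^2(u+\tilde u)-\frac72-\frac{\xi^2}4\Bigr)\ge\frac{5\xi^{1/2}}{2R^2}\Bigl(2|x|^2u-\frac{15}4\Bigr).
\end{align*}
For $6\lambda\le|x|\le R$, Proposition \ref{prop:profile} gives $2|x|^2u\ge\frac{144}{37}-CR^{1/2}\ge\frac{15}4$, so $I\ge0$. For $|x|\le6\lambda$ we have $\psi\ge\frac12$, so $I\ge-C\lambda^{1/2}R^{-5/2}\psi$. The boundary term $-\int_{\partial B_R}w\,\partial_r\psi$ is non-negative. Hence
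\[
\frac d{dt}\int w\psi\,dx\ge-C\lambda^{1/2}R^{-5/2}\int w\psi\,dx .
\]
By \eqref{eq:lamR} and $dt=-4R\,dR$,
\[
\int_{t_1}^{t_*}\lambda^{1/2}R^{-5/2}dt\le C\int_{R_*}^1(R_*^{1/2}+R)R^{-3/2}dR\le C .
\]
On $[0,t_1]$ the drift $x(u+\tilde u)$ is bounded uniformly in $h$. The Gaussian lower bound for the fundamental solution \cite{Ar} gives $w(t_1)\ge ch$ on $B_1$. Since $R(t_1)\ge c$, we conclude that $\int_{B_{R_*}}w(t_*)\,dx\ge ch$, as claimed.

On the other hand, \eqref{eq:barrier} for $\tilde u$ and Proposition \ref{prop:profile} for $u$ give $w\le D_\lambda+C|x|^{-3/2}$. Thus
\[
ch\le4\pi^2\lambda(T-\Theta h)+Ch^{3/2},
\]
and $\kappa_1>0$. Density follows because $u_0\in\mathcal B$ implies $u_0+\theta\varphi\in\mathcal B$ for every $\theta>0$.
\end{proof}

\section{Solutions of every order}\label{sec:all}

We first prescribe $P_0$ approximately. We then tune $n$ parameters by a topological argument, as is customary in constructions of blow-up; see for instance \cite{MZ}.

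Fix $n\ge1$ and $\gamma=2^{-n}/(4n)$, and use the maximum norm on $\R^n$. For $|\alpha|\le2\gamma$ write
\[
p_\alpha(z)=(1-z)^n+\sum_{i=0}^{n-1}\alpha_i(1-z)^i=\sum_{i=0}^nc_i(\alpha)z^i,\qquad\text{so that }\tfrac34\le c_0\le\tfrac54 .
\]

\begin{lemma}\label{lem:data}
For every $\eta>0$ there is $A$ with the following property. For all small $\eps>0$ there are radial data $u_0^\alpha\in C_c^\infty(\R^3)\cap Y_+$, continuous in $\alpha$ with values in $Y$, whose solutions are $A$-admissible and satisfy
\[
\lambda(0)=\eps c_0,\qquad|\eps^{-1}P_0(\eps z)-p_\alpha(z)|\le\eta\quad\text{on }\Sigma_3 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:S},
\begin{equation}\label{eq:Sbound}
|1-S_z(y)|+|z|^{1/2}|\nabla S_z(y)|\le Ce^{-c|y|^2/|z|}.
\end{equation}
By scaling, $\int(1-S_z)|y|^{2i-3}dy$ is a positive multiple of $z^i$ for $i\ge1$. We truncate suitable multiples of $|y|^{2i-3}$ near zero and infinity. By dominated convergence, this gives radial functions $\psi_i\in C_c^\infty(\R^3\setminus\{0\})$ such that $\psi_\alpha=\sum_{i=1}^nc_i\psi_i$ satisfies
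\begin{equation}\label{eq:psi}
\Bigl|c_0+\frac1{4\pi^2}\int(S_z-1)\psi_\alpha\,dy-p_\alpha(z)\Bigr|\le\frac\eta2\qquad(z\in\Sigma_3,\ |\alpha|\le2\gamma).
\end{equation}
Let $\chi$ be a radial cut-off between $B_1$ and $B_2$, and set
\[
u_0^\alpha=\chi Q_{\eps c_0}+w_0,\qquad w_0(x)=\eps^{-1/2}\psi_\alpha(x/\sqrt\eps).
\]
On the support of $w_0$ we have $|x|\simeq\eps^{1/2}$ and $Q_{\eps c_0}\simeq\eps^{-1}$. So $u_0^\alpha\ge0$ and $\lambda(0)=\eps c_0$ for small $\eps$. Also $|w_0|\le C|x|^{-1}\mathbf 1_{B_1}$.

By \eqref{eq:Q}, the function $\Delta u_0^\alpha+\dive(x(u_0^\alpha)^2)$ vanishes outside two sets. On $\{1\le|x|\le2\}$ it is bounded. On the support of $w_0$, which has volume $O(\eps^{3/2})$, it is $O(\eps^{-3/2})$. The solutions, which are regular up to $t=0$, are therefore $A$-admissible with $A$ independent of $\eps$ and $\alpha$.

Let $v=v^0$ and $z\in\Sigma_{3\eps}$. The function $U(0)-w_0$ is bounded, and $[U(0)]_1\le C$. By \eqref{eq:K2} and \eqref{eq:short}, $|v|\le C(|x|^{-1}+\eps^{1/4}|x|^{-3/2})$ on $\Sigma_{3\eps}$. With \eqref{eq:Sbound} we get, for $\zeta$ between $0$ and $z$,
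\begin{gather*}
\int|1-S_z|\,|U(0)-w_0|\,dx\le C\eps^{3/2},\\
\int|\nabla S_{z-\zeta}|\,|xv(v-2Q_1)|\,dx+\int|1-S_{z-\zeta}|\,|av+F|\,dx\le C\eps^{1/2}.
\end{gather*}
We integrate \eqref{eq:outer} in space and use $\int F\,dx=4\pi^2a$ and $M'=aM$. This gives
\[
P_0(z)=\eps c_0+\frac1{4\pi^2}\int(S_z-1)w_0\,dx+\int_0^zaP_0\,d\zeta+O(\eps^{3/2}).
\]
Here $\int(S_z-1)w_0\,dx=\eps\int(S_{z/\eps}-1)\psi_\alpha\,dy$. As $P_0$ is bounded, the formula shows that $P_0=O(\eps)$, so the last integral is $O(\eps^2)$. The lemma follows from \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We take $\eta$ small in terms of $n$, and then $\eps$ small, and use the data of Lemma \ref{lem:data}. By Lemma \ref{lem:dt}, $\lambda(t)\le C\eps$ for $t<\min\{T,\eps\}$.

Let $r_j=2^{-j}$, $s_j=\eps(1-r_j)$ and $\Omega=\{|\zeta|<1:1-\zeta\in\Sigma\}$. This convex set contains $[0,1)$ and the disc $|\zeta|\le\frac34$. If $T>s_j$, define $\beta_j\in\R^n$ and holomorphic functions $h_j,g_j$ on $\Omega$ by
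\[
h_j(\zeta)=\frac{P_{s_j}(\eps-\eps r_j\zeta)}{\eps r_j^n}=\sum_{i=0}^{n-1}\beta_{j,i}\zeta^i+\zeta^n\bigl(1+g_j(\zeta)\bigr).
\]
They depend continuously on $\alpha$. By Cauchy's estimates, $|\beta_0-\alpha|+\sup|g_0|\le C_n\eta$, where $C_n\ge1$ depends only on $n$. We require $10C_n\eta\le\gamma$.

\emph{One step.} Assume that $T>s_j$, $|\beta_j|\le\gamma$ and $|g_j|\le\frac14$. Then $2^{-n-1}\le h_j\le\frac32$ on $[\frac12,1)$. Let $t\in(s_j,s_{j+1}]$ with $t<T$, and let $\Lambda=\max_{[s_j,t]}\lambda$. The error in \eqref{eq:P1} is at most $C\eps^{1/2}\Lambda\le\eta\Lambda$. Hence $\Lambda\le\frac32\eps r_j^n+\eta\Lambda$, and
\begin{equation}\label{eq:trapped}
2^{-n-2}\eps r_j^n\le\lambda(t)\le2\eps r_j^n .
\end{equation}
In particular $T>s_{j+1}$. By \eqref{eq:P2},
\[
|h_{j+1}(\zeta)-2^nh_j(\zeta/2)|\le C\eps^{1/2}r_j^{n/2}\le\eta2^{-j/2}\qquad\text{on }\Omega .
\]
With $\mathsf D=\operatorname{diag}(2^{n-i})_{0\le i<n}$, Cauchy's estimates give
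\begin{equation}\label{eq:step}
|\beta_{j+1}-\mathsf D\beta_j|+\sup_\Omega|g_{j+1}(\zeta)-g_j(\zeta/2)|\le C_n\eta2^{-j/2}.
\end{equation}
Consequently, as long as $|\beta_i|\le\gamma$ for all $i\le j$, we have $|g_{j+1}|\le5C_n\eta\le\frac14$. Only the condition on $\beta_j$ has to be enforced.

\emph{Choice of $\alpha$.} We construct decreasing bounded open sets $O_j\subset\R^n$ with the following properties:
\[
T>s_j\text{ and }|\beta_j|\le\gamma\text{ on }\overline{O_j},\qquad|\beta_j|=\gamma\text{ on }\partial O_j,\qquad\deg(\beta_j,O_j,0)=1 .
\]
Since $|\beta_0-\alpha|\le\gamma/2$, the set $O_0=\{|\alpha|<2\gamma:|\beta_0|<\gamma\}$ has these properties. Given $O_j$, the map $\beta_{j+1}$ is defined and continuous on $\overline{O_j}$. On $\partial O_j$ we have $|\mathsf D\beta_j|\ge2\gamma$ and, by \eqref{eq:step}, $|\beta_{j+1}-\mathsf D\beta_j|\le\gamma/2$. So $|\beta_{j+1}|>\gamma$ on $\partial O_j$, and $\deg(\beta_{j+1},O_j,0)=1$. By excision, $O_{j+1}=\{\alpha\in O_j:|\beta_{j+1}|<\gamma\}$ has the required properties.

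The compact sets $\overline{O_j}$ are non-empty and decreasing, so they have a common point $\alpha$. For this $\alpha$, the bound \eqref{eq:trapped} holds for every $j$. Thus $T=\eps$, and $\lambda(t)/(T-t)^n$ is bounded above and below. The order is $n$.
\end{proof}

\section{A lower bound for rough fields}\label{sec:rough}

We use the local theory of \cite[Section 3]{L}. Non-negative bounded integrable solutions of \eqref{eq:general} satisfy Duhamel's formula, conserve mass and obey the comparison principle. Moreover
\[
\norm{\nabla G_t*(bw)}_\infty\le Ct^{-1+\frac{dk_c}2}\norm w_\infty,\qquad\norm{\nabla G_t*(bw)}_1\le Ct^{-\frac12}\bigl(\norm w_1+\norm w_\infty\bigr).
\]
A flow which preserves order and mass is a contraction in $L^1$ \cite{CT}; here this is applied on successive short time intervals.

\begin{proof}[Proof of Theorem \ref{thm:rough}]
We first obtain regularity in time by the parameter trick of Angenent \cite{An}. For $\theta$ near $1$, the function $u_\theta(t)=u(\theta t)$ satisfies
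\[
u_\theta(t)=G_{\theta t}*u_0-\theta\int_0^t\nabla G_{\theta(t-s)}*\bigl(b\,u_\theta(s)^{1+k}\bigr)\,ds .
\]
The derivatives of the two kernels in $\theta$ obey the same bounds as the kernels. The singular Gronwall inequality gives $\norm{u_\theta(t)-u(t)}_{L^1\cap L^\infty}\le C|\theta-1|$ on compact subsets of $[0,T)$. So $u$ is locally Lipschitz from $(0,T)$ to $L^1\cap L^\infty$.

Let $t_0=T/2$, $w(t)=u(t+h)-u(t)$ and $m(t)=\sup_{s\le t}\norm{u(s)}_\infty$. For small $h>0$ we have $\norm{w(t_0)}_\infty\le Ch$ and, by contraction, $\norm{w(t)}_1\le Ch$ for $t_0\le t<T-h$. Let $\tau>0$. We write Duhamel's formula for $w(s)$ starting from the time $\max\{t_0,s-\tau\}$, and obtain
\[
\sup_{[t_0,t]}\norm w_\infty\le Ch\,(1+\tau^{-d/2})+C\,m(t+h)^k\,\tau^{dk_c/2}\sup_{[t_0,t]}\norm w_\infty .
\]
Choose $\tau$ so that the last coefficient equals $\frac12$, and let $h\to0$. This gives $m'\le C(1+m^{k/k_c})$ almost everywhere on $(t_0,T)$. Since $m(t)\to\infty$ as $t\uparrow T$, integration from $t$ to $T$ yields $m(t)^{1-k/k_c}\le C(T-t)$ for $t$ close to $T$.
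\end{proof}

\end{document}
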